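\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cO}{\overline\Omega}
\newcommand{\cS}{\overline S}
\newcommand{\eps}{\varepsilon}
\begin{document}

\title{The exact range of regular reflection\\ in self-similar potential flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study self-similar reflection of a shock in a corner, for polytropic potential flow. Elling proved that transonic regular reflection exists for parameters close to those of a trivial reflection.

We determine all parameters for which a local regular reflection of weak or critical type extends to a global one without further shocks. The answer compares the corner angle with the normals of the two possible reflected shocks.

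In the transonic range this proves the transition criterion conjectured by Elling in 2009. For the classical wedge problem it gives von Neumann's detachment conjecture for every incident shock strength, including the detachment angle itself.
\end{abstract}

\section{Introduction}

\subsection{The transition problem}

In a \emph{regular reflection} (RR) an incident and a reflected shock meet at a point $P$ of a solid wall. Whether this can happen \emph{locally} is an algebraic question. Whether the local pattern belongs to a \emph{global} flow depends on the rest of the domain. The \emph{detachment criterion} says that it always does. The \emph{sonic criterion} requires the flow behind $P$ to be supersonic; see \cite{vN,BD}.

We consider the self-similar problem of \cite{E-sonic}. The reflection wall and an opposite wall form a corner of angle $\omega\in(0,\pi)$, written $180^\circ-\theta$ in that paper. The incident shock starts in the corner at time zero, and the gas behind it moves along the opposite wall. In the classical wedge problem the incident shock is perpendicular to the opposite wall and $\omega>\pi/2$.

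\subsection{Weak- and strong-type}

Given the flow behind the incident shock, there are at most two reflected shocks through $P$, called \emph{weak-type} and \emph{strong-type}. When they coincide they are \emph{critical-type}. Let $\beta_w$ and $\beta_s$ be the angles that their normals form with the reflection wall. Then $\beta_s\le\beta_w<\pi/2$. The weak-type shock is \emph{transonic}, \emph{sonic} or \emph{supersonic} according to the Mach number $L_w$ behind it, seen from $P$.

Once the local RR is fixed, $\omega$ is the only remaining parameter. If $\omega=\beta_w$ or $\omega=\beta_s$, one of the two straight shocks is perpendicular to the opposite wall and gives a global flow, the \emph{trivial RR}.

\subsection{Transition}

The main theorem of \cite{E-sonic} constructs transonic RR for $\omega$ close to $\beta_w$, which refutes the sonic criterion. In \cite{E-det} Elling showed that there is no transonic RR for $\omega<\beta_s$. He conjectured that the global flow is RR exactly when local RR exists and $\omega\ge\beta_s$, his \emph{angle condition}. He constructed supersonic RR for $\omega\ge\beta_w$ under two technical hypotheses \cite{E-rr}, and excluded nontrivial strong-type RR in \cite{E-strong}.

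For the classical problem the strongest results are due to Chen and Feldman \cite{CF10,CF18}. If the flow behind the incident shock is subsonic or sonic relative to the wedge, they obtain RR for all wedge angles above the detachment angle. Otherwise they reach either the detachment angle or an unspecified larger angle at which the reflected shock touches the wedge tip. Chen, Feldman and Xiang \cite{CFX,CFXu} proved convexity of these shocks and uniqueness in the corresponding class.

\subsection{Results}

By a global RR we mean a flow with no shocks other than the incident and reflected ones. Behind the reflected shock it is subsonic, apart from the usual zones of constant state (Definition \ref{def:rr}). Theorem \ref{th:main} shows, for every adiabatic exponent $\gamma>1$:
\begin{quote}
1. A local RR of weak or critical type extends to a global RR if and only if either $\omega\ge\beta_w$, or $\beta_s<\omega<\beta_w$ and $L_w\le1$.
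\end{quote}
Thus the small interval of \cite{E-sonic} can be replaced by the whole interval $(\beta_s,\pi)$, and by nothing larger. Adding the strong-type trivial RR at $\omega=\beta_s$, we obtain:
\begin{quote}
2. In the transonic and sonic range, Elling's criterion is correct.
\end{quote}
Since $\beta_w<\pi/2$, the first alternative covers every obtuse corner:
\begin{quote}
3. In the classical problem every local RR of weak or critical type extends to a global RR. The reflected shock that we construct is attached to the tip exactly when a steady shock can be attached there.
\end{quote}

We do not prove uniqueness, and we do not treat the Euler equations with vorticity. We also leave open what happens for $L_w>1$ and $\beta_s<\omega<\beta_w$, where the theorem excludes the simple pattern. A computation in \cite{E-det} shows a regular reflection followed by a further shock in this range.

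\subsection{Other remarks}

The proof has three main steps. First, a count of nodal domains shows that the shock is convex or concave, whatever the elliptic operator. Second, we may therefore cut off the equation so that it is always elliptic, and solve it by a degree argument starting at the trivial RR. Third, a single barrier for the enthalpy removes the cutoff. The same barrier produces the constant supersonic zones, so no separate analysis at sonic arcs is needed.

Several ideas come from earlier work. The linearization at the trivial RR and its index are those of \cite{E-sonic}. The barrier refines the ellipticity principle of Elling and Liu \cite{EL05,EL08}. Elliptic cutoffs, degree theory and barriers that keep the shock from vanishing are used in \cite{CF18}. Level set arguments for the shape of shocks appear in \cite{CFX} and, for steady flow, in \cite{E-bow}. In the attached case our free boundary problem has the same form as the one solved in \cite{CCHLW} for a four-shock Riemann problem, so that part of the theorem overlaps with their result; see also \cite{BCF}.

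\section{Self-similar potential flow}

\subsection{Equations}

Write $e_\beta=(\cos\beta,\sin\beta)$ and $e_\beta^\perp=e_{\beta+\pi/2}$. We choose the frame and units in which the gas between the incident and reflected shocks is at rest, with density $1$, sound speed $1$ and potential $0$. For a potential $\psi(\xi)$, $\xi=x/t$, put $v=\nabla\psi$, $H=\nabla^2\psi$ and
\[
z=v-\xi,\qquad E=\tfrac12|\xi|^2-\psi+\tfrac1{\gamma-1},\qquad h=E-\tfrac12|z|^2 .
\]
Density, sound speed and pseudo-Mach number are given by $c^2=\rho^{\gamma-1}=(\gamma-1)h$ and $L=|z|/c$. The equation is
\begin{equation}\label{eq:pf}
\nabla\cdot(\rho z)+2\rho=0,
\end{equation}
which for smooth flow means $(I-c^{-2}z\otimes z):H=0$. We have
\begin{equation}\label{eq:grad}
\nabla E=-z,\qquad\nabla h=-Hz,\qquad L<1\iff h>\kappa E,\quad\text{where }\kappa=\tfrac2{\gamma+1}<1 .
\end{equation}

\subsection{Shock conditions}

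Consider a shock running into the gas at rest. Let $\nu=e_\beta$ be its upstream normal, $\tau=e_\beta^\perp$ its tangent, and $k=d\beta/ds$, where $s$ is arc length in the direction $\tau$. Put $\sigma=\xi\cdot\nu$ and, from now on, $t=\xi\cdot\tau$. The Rankine--Hugoniot and entropy conditions say that on the downstream side
\begin{equation}\label{eq:rh}
\psi=0,\qquad \sigma>1,\qquad v=\delta(\sigma)\nu .
\end{equation}
Here $\delta>0$ solves $\rho m=\sigma$, with $m=\sigma-\delta$ and $h=\frac1{\gamma-1}+\sigma\delta-\frac12\delta^2$. It is standard that $\delta$ is smooth and increases from $0$ to $\infty$, that $\delta=O(\sigma-1)$ as $\sigma\downarrow1$, and that $0<m<c$. We set $\delta=0$ for $\sigma\le1$. Differentiating $\rho m=\sigma$ gives
\begin{equation}\label{eq:dprime}
(c^2-m^2)\delta'=\delta\,(m+c^2/\sigma).
\end{equation}
Along the shock $d\sigma/ds=kt$, so
\begin{equation}\label{eq:Hshock}
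z=-m\nu-t\tau,\qquad H_{\tau\tau}=\delta k,\qquad H_{\nu\tau}=\delta'tk .
\end{equation}

\subsection{Shock polar}

Let the reflection wall lie on the line $\xi_2=d>0$, with the gas above it, and let $P=(p,d)$ with $p>0$. The slip condition there is $v_2=d$. Behind a shock through a point $X$ with normal $e_\beta$, the value of $v_2$ is
\[
V_X(\beta)=\delta(X\cdot e_\beta)\sin\beta .
\]
We use the following facts from \cite[Theorem 1]{E-sonic} and \cite{EL08}. The shock polar $\beta\mapsto\delta(P\cdot e_\beta)e_\beta$ is a regular, strictly convex curve. Strong- and critical-type shocks are transonic, and so is every shock on the polar that is stronger than a sonic one.

For $\beta<\pi/2$, $V_P(\beta)$ increases with $p$, strictly where it is positive. Also $V_P(\beta)<d$ for $\beta\le\arg P$ and for $\beta\ge\pi/2$, because $\delta(\sigma)<\sigma$. Hence there is $p_*>0$ such that $V_P(\beta)=d$ is solvable exactly for $p\ge p_*$. Its solutions satisfy
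\[
\arg P<\beta_s\le\beta_w<\pi/2 ,
\]
and $V_P>d$ exactly on $(\beta_s,\beta_w)$. For $p=p_*$ the two solutions coincide. For $p>p_*$ they are distinct and $V_P'(\beta_w)<0$. The angle $\beta_w=\beta_w(p)$ is continuous and increasing.

A subscript $w$ refers to the constant state behind the straight shock through $P$ with normal $e_{\beta_w}$. Its potential is $\ell_w=\delta_w(\xi\cdot e_{\beta_w}-\sigma_w)$, and $L_w=|P-v_w|/c_w$.

\subsection{Global reflections}

The gas at rest slips along the opposite wall, so that wall lies on a line through the origin. The corner is therefore $O=(o,d)$ with $o=d\cot\omega$, where $\arg P<\omega<\pi$. The fluid domain is $W=\{O+x_1e_0+x_2e_\omega:x_1,x_2>0\}$.

The reflected shock $S$ runs from $P$ to a point $Q$ of the opposite wall and cuts off a bounded region $\Omega\subset W$. Let $B=OP$ and $A=OQ$; the sets $A,B,S$ exclude their endpoints. The slip conditions are
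\begin{equation}\label{eq:slip}
v_2=d\quad\text{on }B,\qquad v\cdot e_\omega^\perp=0\quad\text{on }A .
\end{equation}
The shock is \emph{attached} if $Q=O$. This requires $V_O(\beta)=d$ for some $\beta\ge\pi/2$, so by mirror symmetry it requires $o\le-p_*$.

\begin{definition}\label{def:rr}
A \emph{global RR} consists of a $C^1$ arc $\cS$ with $S\subset W$, no two of whose normals are opposite, and a function $\psi\in C^1(\cO)$, with the following properties.
\begin{itemize}
\item[(a)] $\psi$ is a weak solution of \eqref{eq:pf} with $\rho>0$. It satisfies \eqref{eq:slip}, and \eqref{eq:rh} on $\cS$, with $\beta=\beta_w$ at $P$.
\item[(b)] $\psi=\ell_w$ and $v=v_w$ on
\[
Z=\{\xi\in\cO:\ \arg\xi\le\beta_w,\ \xi\cdot e_{\beta_w}\le\sigma_w,\ |\xi-v_w|\ge c_w\}.
\]
If $S$ is attached, the mirror image of this condition holds on the corresponding set $Z'$ for the weak- or critical-type shock through $O$. Otherwise $Z'=\emptyset$.
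\item[(c)] On $\cO\setminus(Z\cup Z'\cup\{O,P,Q\})$, $\psi$ and $S$ are smooth and $L<1$.
\end{itemize}
\end{definition}

The set $Z$ is the usual zone between $P$ and the sonic arc. It is empty for $L_w<1$ and equals $\{P\}$ for $L_w=1$.

The incident shock is a ray from $P$ in $\overline W$, upstream of the straight reflected shock. The shocks $S$ that we construct meet it only at $P$. Indeed, they either lie on the downstream side of the straight reflected shock, or are seen from $P$ in directions between $\omega+\pi/2$ and $\pi$, while the direction of the ray is at most $\omega$. So the incident shock and the two constant states beside it complete $\psi$ to a weak solution in all of $W$.

\section{Shape of the reflected shock}

\subsection{A cutoff problem}

For small $\eps>0$ fix a smooth function $\Lambda_\eps$ with $0\le\Lambda_\eps'\le1$, $\Lambda_\eps(x)=x$ for $x\le1-2\eps$, and $\Lambda_\eps(x)=1-\eps$ for $x\ge1$. Put $L=\infty$ where $h\le0$, and
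\[
\Lambda=\Lambda_\eps(L^2)\le L^2,\qquad a=I-\Lambda\frac{z\otimes z}{|z|^2}.
\]
For $E>0$ the matrix $a$ is a smooth function of $(z,E)$, and $\eps I\le a\le I$.

We also let $O$ slide along the reflection wall, keeping the conditions \eqref{eq:slip}. For $p\ge p_*$ we admit two kinds of triples $(p,o,\omega)$:
\begin{itemize}
\item[(I)] $\omega>\beta_s$ and $o=d\cot\omega>-p_*$;
\item[(II)] $\omega=\pi-\beta_w(p')$ and $-p'\le o\le d\cot\omega$, for some $p'\ge p_*$.
\end{itemize}
Kind (I) is the physical problem. In kind (II) the wall $A$ is artificial; it will shrink to a point as $o\downarrow-p'$. A triple is \emph{regular} if $p>p_*$ and, for kind (II), $o>-p'$. Always $O\cdot e_\omega^\perp\ge0$, with equality for kind (I). For $\omega\ge\beta_w$ we have
\begin{equation}\label{eq:VO}
V_O<d\ \text{ on }[\beta_w,\omega],\quad\text{except that $V_O(\omega)=d$ if $o=-p'$.}
\end{equation}
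If $o\ge0$, this follows from $V_O(\beta)<|O|\sin\omega=d$. If $o<0$, it is the mirror image of the facts about $V_P$.

\begin{definition}
An \emph{$\eps$-flow} for a regular triple consists of an arc $S$ as in Definition \ref{def:rr}, with $Q\ne O$, and a function $\psi\le0$ in $C^1(\cO)\cap W^{2,2}(\Omega)$. Both are smooth except at $O,P,Q$. We require $a:H=0$ in $\Omega$, \eqref{eq:slip}, \eqref{eq:rh} on $\cS$, and $\beta=\beta_w$ at $P$.
\end{definition}

Constants $C$ depend on $\gamma$, $d$ and a compact set of triples, which need not be regular. They do not depend on $\eps$ unless we say so. Note that $v(O)=v_O:=(d\cot\omega,d)$. At $Q$ both \eqref{eq:rh} and \eqref{eq:slip} hold, so $\nu=e_\omega$ there. Thus $\beta$ goes from $\beta_w$ to $\omega$ along $S$, within an interval of length less than $\pi$.

\subsection{Convexity}

In this subsection $a$ may be any smooth positive definite matrix on $\cO\setminus\{O,P,Q\}$, and $o<p$ and $\omega$ are arbitrary. We do not use $\psi\le0$ or $\psi\in W^{2,2}$.

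If $\ell$ is affine, then $g=\psi-\ell$ solves $a:\nabla^2g=0$. Its outer normal derivatives on $A$ and $B$ are constants, denoted $g_A$ and $g_B$. We will often use the following remark about the convex corner $O$.
\begin{quote}
$(*)$ If a $C^1$ function has a maximum at $O$, its gradient there is a nonnegative combination of the two outer normals. So either the gradient vanishes or one of the outer normal derivatives is positive.
\end{quote}

\begin{lemma}\label{lem:max}
(a) If $g_A,g_B\le0$, then $g$ attains its maximum on $\cS$. If $g_A,g_B\ge0$, it attains its minimum there.

(b) Let $u=e\cdot v$ for a fixed vector $e$, or $u=U:=(\xi-O)\cdot v-\psi$. Then $u$ attains its extrema on $\cS\cup\{O\}$. On a subdomain cut off by a curve $\Gamma$, it attains them on $\Gamma$ or on the part of $\cS\cup\{O\}$ in that subdomain. In particular $v(\cO)$ lies in the convex hull of $v(\cS)\cup\{v_O\}$.
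\end{lemma}
\begin{proof}
(a) For $\eta>0$ the function $g+\eta\,e_{\omega/2}\cdot\xi$ has negative outer normal derivatives on both walls. By the maximum principle and $(*)$, its maximum is on $\cS$. Let $\eta\downarrow0$. The minimum is treated in the same way.

(b) Since $a:H=0$, the eigenvalues of $H$ are locally comparable in size. As $\nabla u=He$ or $\nabla u=H(\xi-O)$, differentiating the equation shows that $|a:\nabla^2u|$ is locally bounded by a multiple of $|\nabla u|$. So the strong maximum principle and Hopf's lemma apply to $u$.

On a wall, $H$ is diagonal in the frame of the wall. At an extremum there the tangential derivative of $u$ vanishes. This forces $H=0$, unless $e$ is normal to the wall, and so contradicts Hopf's lemma if $u$ is not constant. The exceptional vectors $e$ follow by continuity.
\end{proof}

\begin{proposition}\label{prop:shape}
One of the following holds.
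\begin{itemize}
\item \emph{Trivial case:} $\omega=\beta_w$ and $\psi=\ell_w$.
\item \emph{Convex case:} $\omega>\beta_w$, and $k\ge0$ and $\delta\sin\beta\le d$ on $S$.
\item \emph{Concave case:} $\beta_s<\omega<\beta_w$, and $k\le0$ and $\delta\sin\beta\ge d$ on $S$.
\end{itemize}
\end{proposition}
\begin{proof}
Fix $X\in S$ where $k\ne0$ and $\beta\ne\omega$. Subtract the tangent plane at $X$:
\[
g=\psi-\delta_X(\xi\cdot\nu_X-\sigma_X),\qquad g_A=\delta_X\sin(\omega-\beta_X)\ne0,\qquad g_B=\delta_X\sin\beta_X-d .
\]
Let $D$ be a component of $\{g\ne0\}$ in $\cO$, and let $Y\in D$ be a point where $|g|$ is largest. We claim that $Y$ can be given one of three labels:
\[
P:\ Y=P;\qquad B:\ Y\in\overline B,\ g(Y)g_B>0;\qquad A:\ Y\in\overline A,\ g(Y)g_A>0 .
\]
The strong maximum principle excludes $Y\in\Omega$. Suppose $Y\in S$. The tangential derivative of $g$ vanishes there and opposite normals do not occur, so $\nu_Y=\nu_X$. Then
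\[
g(Y)=\delta_X(\sigma_X-\sigma_Y),\qquad g_\nu(Y)=\delta(\sigma_Y)-\delta(\sigma_X).
\]
These have opposite signs, which is impossible at a maximum of $|g|$. On $A$ and $B$ the claim is Hopf's lemma. At $O$ it follows from $(*)$. At $Q$ it holds because $S$ arrives in the direction of the outer normal of $A$.

By \eqref{eq:Hshock}, $g$ has the sign of $k$ on $S$ on both sides of $X$. Since $H(X)$ is indefinite, $g$ has the opposite sign along a short segment from $X$ into $\Omega$. Let $D_1,D_2,D_3$ be the components that contain, respectively, the piece of $S$ towards $P$, the segment, and the piece of $S$ towards $Q$. Let $Y_1,Y_2,Y_3$ be corresponding extremal points.

Join $X$ to $Y_2$ by a crosscut of $\Omega$ that lies in $D_2$ apart from $X$. It separates $D_1$ from $D_3$. So $Y_1,Y_2,Y_3$ are distinct and occur in this order along $P\to O\to Q$. The signs of $g$ at these points alternate, while each label determines a sign. Hence the labels are $P,B,A$, in this order. We conclude that
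\begin{equation}\label{eq:signs}
k\,(\omega-\beta)>0\quad\text{and}\quad k\,(d-\delta\sin\beta)>0\qquad\text{wherever $k\neq0$ and $\beta\ne\omega$.}
\end{equation}

Thus $(\beta-\omega)^2$ is nonincreasing along $S$, and $\beta$ is monotone. If $\omega=\beta_w$, then $S$ is straight, and Lemma \ref{lem:max}(a) gives $\psi=\ell_w$. Otherwise the inequalities for $\delta\sin\beta$ follow from \eqref{eq:signs} by continuity, because $\delta\sin\beta$ is constant on straight pieces.

Finally let $\omega<\beta_w$. Then $\xi\cdot e_\omega$ decreases along $S$, strictly near $P$, so $\sigma(Q)<P\cdot e_\omega$. Therefore $V_P(\omega)>\delta(\sigma(Q))\sin\omega\ge d$, which gives $\omega>\beta_s$.
\end{proof}

From now on we count the trivial case as convex.

\subsection{Bounds}

\begin{proposition}\label{prop:bounds}
Every $\eps$-flow satisfies $|\xi|,|v|,|\psi|\le C$ in $\Omega$ and $\sigma\ge1+1/C$ on $S$. The domain $\Omega$ is star-shaped with respect to a disc of radius $1/C$. In the concave case $|Q-O|\ge1/C$. Moreover
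\begin{equation}\label{eq:energy}
\int_\Omega(1-\Lambda)|H|^2\le C .
\end{equation}
\end{proposition}
\begin{proof}
\emph{Concave case.} The triple is of kind (I), and $\Omega$ lies in the triangle $W\cap\{\xi\cdot e_\omega<P\cdot e_\omega\}$. From $\delta\sin\beta\ge d$ we get $\sigma\ge\delta^{-1}(d)>1$ and $|Q|\ge\delta^{-1}(|O|)>|O|$. On $S$ we have $(\xi-O)\cdot\nu\ge|Q-O|\cos\beta_w$. So $\Omega$ is star-shaped with respect to a disc near $O$.

\emph{Convex case.} Now $\Omega$ is convex. The inequality $\delta\sin\beta\le d$ bounds $\sigma$ from above, and hence bounds $\Omega$. For the lower bounds we use a radial barrier. Let $r=|\xi|$, and note that $r\ge d$ on $\overline W$. Choose $M$ large and then $\mu>0$ small, depending only on $\gamma$ and $d$, and put
\[
r_1=\max(1,d)+\mu,\qquad r_2^2=r_1^2+\mu,\qquad u_1=M\mu^{1/4}\Big(\frac{r_2^2}{r^2}-1\Big)^{3/4},
\]
\[
u=\delta(r_1)+u_1,\qquad\psi_*=-\int_r^{r_1}u\,dr\qquad(d\le r\le r_1).
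\]
Then $u<d$, $u_1\ge M\mu/C$, and $r_1<\delta^{-1}(d)<|P|$.

Consider a point where $\psi\le0$ and $\nabla\psi=\nabla\psi_*$. There $|z|=r-u$ and $h\ge\frac1{\gamma-1}+ru-\frac12u^2$. We claim that $a:\nabla^2\psi_*=(1-\Lambda)u'+u/r$ is negative, that is,
\begin{equation}\label{eq:radial}
\tfrac32(1-\Lambda)r_2^2\,u_1>(r_2^2-r^2)\,u .
\end{equation}
If $d\le1$, then $\delta(r_1)=O(\mu)$, so $u<\frac32u_1$. Also $c\ge1$, so $1-\Lambda\ge1-r^2+du\ge r_2^2-r^2$. This gives \eqref{eq:radial}. If $d>1$, then $r=d+O(\mu)$ and $u=\delta(d)+O(M\mu)$. So $L$ is at most $m/c+O(M\mu)$, with $m/c<1$ evaluated at $\sigma=d$. The left side of \eqref{eq:radial} is then at least $M\mu/C$, and the right side is at most $C\mu$.

Extend $\psi$ by zero. Suppose that $\psi-\psi_*$ has a positive maximum over $K=\overline W\cap\{r\le r_1\}$, at a point $X$. Then $r(X)<r_1$. We rule out each possible position.
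\begin{itemize}
\item The point of $\overline W$ nearest to the origin lies in $\overline B$. Moving towards it increases $-\psi_*$. So $X\in\cO$.
\item If $X\in\cS$, then $r$ has a local minimum along $\cS$ at $X$, so $t=0$. At $Q$ this uses $t(Q)=O\cdot e_\omega^\perp\ge0$. Thus $\sigma=r$ and $(\psi-\psi_*)_\nu=\delta(r)-u<0$, which is impossible.
\item The outer normal derivative of $\psi-\psi_*$ is $-d+ud/r<0$ on $B$, and $-(u/r)\,O\cdot e_\omega^\perp\le0$ on $A$. This excludes $B$ and, by $(*)$, $O$.
\item So $X\in\Omega\cup A$ and the gradient of $\psi-\psi_*$ vanishes at $X$. Its Hessian is then nonpositive, contradicting \eqref{eq:radial}.
\end{itemize}
Hence $\psi\le\psi_*$ on $K$, and so $K\subset\cO$.

For $\beta\in[\beta_w,\omega]$ the point $\max(r_1,d/\sin\beta)\,e_\beta$ lies in $K$ or in $\overline B$. By convexity $\sigma\ge r_1$ on $S$. If $\omega\ge\pi/2$, then $(0,r_1)\in\cO$. If $\omega<\pi/2$, then
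\[
|Q-O|\ge\max\big(r_1-d/\sin\omega,\ (p-o)\cos\omega\big)\ge1/C .
\]
In both cases $\Omega$ contains a triangle with base $B$ and height $1/C$, and hence a disc as required.

\emph{Both cases.} Lemma \ref{lem:max}(b) bounds $v$, and hence $\psi$. In a frame whose first axis is parallel to $z$, the equation reads $H_{22}=-(1-\Lambda)H_{11}$. So $(1-\Lambda)|H|^2\le-2\det H$. Finally $2\int_\Omega\det H=\oint v\times dv$. The form $v\times dv$ equals $0$ on $A$, $-d\,dv_1$ on $B$, and $\delta^2d\beta$ on $S$. Since $\beta$ is monotone, the integral is bounded.
\end{proof}

\subsection{Continuity of the velocity}

\begin{proposition}\label{prop:cont}
Consider $\eps_n$-flows whose triples converge to a triple of kind (I) or (II). Suppose that $1-\Lambda$ has a positive lower bound near a point $X$, uniformly in $n$. Then for any $r_n\to0$ the oscillation of $v_n$ on $\cO_n\cap B_{r_n}(X)$ tends to zero. If $X$ is the limit corner, then $|Q_n-O_n|$ is bounded below unless the limit triple has $o=-p'$.
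\end{proposition}
\begin{proof}
We pass to subsequences freely. By Proposition \ref{prop:bounds}, the $\Omega_n$ are images of the unit disc under uniformly bi-Lipschitz maps. Apply the Courant--Lebesgue argument in the disc: by \eqref{eq:energy} and Cauchy--Schwarz, among concentric circles with radii in $(\varrho,\sqrt\varrho)$ there is one on which $\int\sqrt{1-\Lambda}\,|dv|\le C|\log\varrho|^{-1/2}$.

This gives subdomains $D_n\supset\Omega_n\cap B_{r_n}(X)$ that shrink to $X$, each cut off by a single curve $\Gamma_n$, with
\begin{equation}\label{eq:CL}
\int_{\Gamma_n}\sqrt{1-\Lambda}\,|dv_n|\to0 .
\end{equation}
We may assume that $\overline D_n$ contains exactly those vertices that converge to $X$. By hypothesis, $v_n$ converges on $\Gamma_n$ to a constant $v_0$. This is the only use of the hypothesis.

By Lemma \ref{lem:max}(b), it remains to show that $v_n\to v_0$ on $\cS_n\cap\overline D_n$, and at $O_n$ if $O_n\in\overline D_n$. Since $v=\delta(\xi\cdot e_\beta)e_\beta$ and $\beta$ is monotone, it suffices to check the two ends of the shock arc. There are five cases, according to the vertices in $\overline D_n$.
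\begin{itemize}
\item No vertex. The ends of the arc, if there is one, lie on $\Gamma_n$.
\item $P$. Then $\Gamma_n$ joins $B$ to $S$. So $v_0$ has a direction $\beta$ between $\beta_w$ and $\omega$ with $V_P(\beta)=d$. By Proposition \ref{prop:shape} and the choice of triples, this forces $\beta=\beta_w$.
\item $Q$ alone. Then $\Gamma_n$ joins $S$ to $A$, so $v_0$ has direction $\omega$.
\item $O$ alone. Then $\Gamma_n$ joins $A$ to $B$, so $v_0=v_O$.
\item $O$ and $Q$. This is the convex case, and $\Gamma_n$ joins $S$ to $B$. So $v_0$ has a direction $\beta\in[\beta_w,\omega]$ with $V_O(\beta)=d$. By \eqref{eq:VO}, $o=-p'$, $\beta=\omega$ and $v_0=v_O$.
\end{itemize}
The last case also proves the statement about $Q_n$.
\end{proof}

\section{Large perturbations of weak trivial RR}

\subsection{Coordinate transform}

We fix the domain by projecting the graph of $\psi$ from the point $(O,0)$. Let $T=\{\zeta:\zeta_1,\zeta_2>0,\ \zeta_1+\zeta_2<1\}$. To a function $R\in W^{2,q}(T)$, $q>2$, associate
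\begin{equation}\label{eq:transform}
\xi=O+R(\zeta)(\zeta_1e_0+\zeta_2e_\omega),\qquad\psi=-R(\zeta)(1-\zeta_1-\zeta_2).
\end{equation}
Suppose $R>0$ and $R+\zeta\cdot\nabla R>0$ on $\overline T$. Then $\zeta\mapsto\xi$ is a $C^1$ diffeomorphism onto a region $\cO$. It takes the legs of $T$ to $B$ and $A$, and the hypotenuse to an arc $S$ on which $\psi=0$. Differentiating along rays gives, with $U$ as in Lemma \ref{lem:max},
\[
U=R^2/(R+\zeta\cdot\nabla R).
\]
In particular $v\cdot(\xi-O)>0$ on $\cS$, so $v=|v|\nu\ne0$ there. Where $U>0$, both $R$ and $\nabla R$ are smooth functions of $(\xi,\psi,v)$.

Fix $\eps$ and a regular triple. Join the trivial triple $(p,d\cot\beta_w,\beta_w)$ to it by a smooth path of regular triples, indexed by $\lambda\in[0,1]$. To do so, first change $\omega$ within kind (I), and then, for kind (II), decrease $o$. This is possible because $d\cot\beta_w(p')\le d\cot\beta_w(p_*)<p_*$.

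Let $\mathcal U$ be the open set of pairs $(\lambda,R)$ for which the two inequalities above hold, no two normals of $\cS$ are opposite, and $\beta\in(\beta_s,\pi)$ at $\zeta=(1,0)$. On $\mathcal U$ define
\[
F(\lambda,R)=\Big(a:H,\ \ (v_2-d)|_B,\ \ v\cdot e_\omega^\perp|_A,\ \ \big(|v|\delta^{-1}(|v|)-\xi\cdot v\big)|_S,\ \ R(1,0)-p+o\Big),
\]
pulled back to $T$. It takes values in the product of $L^q(T)$, three spaces $W^{1-1/q,q}$ on the sides, and $\R$. It is smooth, since $W^{1,q}$ and its trace spaces are algebras of continuous functions and $H$ is affine in $\nabla^2R$.

A zero of $F$ is $C^{1,\alpha}$. By Schauder theory for oblique problems \cite{GT,Lie} it is smooth away from the vertices. So it is an $\eps$-flow.

\subsection{Linearization and degree}

A variation $\dot R$ changes $\psi$, at fixed $\xi$, by $\dot\psi=-U\dot R/R$. So, up to nonvanishing factors and the change of variables, the principal part of $D_RF$ consists of $a:\nabla^2$ and the boundary derivatives along
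\[
b_B=e_{\pi/2},\qquad b_A=e_\omega^\perp,\qquad b_S=(\delta/\delta')\nu-t\tau .
\]
At a zero of $F$, the two vectors meeting at each vertex are independent. This is clear at $O$ and $Q$. At $P$ it follows from
\begin{equation}\label{eq:weaktype}
b_S\cdot e_0=V_P'(\beta_w)/\delta'<0 .
\end{equation}

\begin{proposition}\label{prop:exist}
For every regular triple and every small $\eps>0$ there is an $\eps$-flow.
\end{proposition}
\begin{proof}
Constants in this proof may depend on $\eps$.

\emph{Compactness.} For all zeros of $F$ we have $|Q-O|\ge1/C$, by Proposition \ref{prop:cont}. It follows that $(\xi-O)\cdot\nu\ge1/C$ on $S$. In the concave case this was shown above. In the convex case,
\[
(\xi-O)\cdot\nu\ge\max\big((p-o)\cos\beta,\ |Q-O|\cos(\omega-\beta)\big)\ge1/C .
\]
The convex hull in Lemma \ref{lem:max}(b) stays away from $0$, so $U(O)=\int_A|v|\,ds\ge1/C$. By the same lemma $U\ge1/C$ on $\cO$. Also $R\ge1/C$, since $R$ is bounded below by a multiple of $|\xi-O|+|\psi|$.

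By Proposition \ref{prop:cont} the zeros are therefore precompact in $C^1(\overline T)$, and their limits satisfy the strict conditions defining $\mathcal U$. None of this depends on $q$. Proposition \ref{prop:corner}(a) below now bounds the zeros in $W^{2,q_0}$, for some $q_0>2$. Interior Schauder estimates give convergence in $C^2_{\rm loc}(T)$. So for $2<q<q_0$ the zero set is compact in $\mathcal U$. Taking $q$ close to $2$, Proposition \ref{prop:corner}(b) shows that $D_RF$ is semi-Fredholm at every zero.

\emph{The trivial flow.} For $\lambda=0$ the only zero is $\psi=\ell_w$, by Proposition \ref{prop:shape}. There $H=0$, $\Omega$ is a triangle and $R$ is smooth. An element of the kernel of $D_RF$ satisfies
\[
a:\nabla^2\dot\psi=0,\qquad \dot\psi_A=\dot\psi_B=0,\qquad b_S\cdot\nabla\dot\psi+\dot\psi=0\ \text{ on }S,\qquad\dot\psi(P)=0 .
\]
As in Lemma \ref{lem:max}(a), $\dot\psi+\eta\,e_{\omega/2}\cdot\xi$ has its maximum on $\cS$. The vector $b_S$ points out of $\Omega$, and at $Q$ it is a positive multiple of $e_\omega$. So $\dot\psi\le C\eta$ at the maximum point. Letting $\eta\downarrow0$ gives $\dot\psi\le0$, and likewise $\dot\psi\ge0$. The kernel is trivial.

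To find the index, deform $b_S$ linearly into the constant vector $b_S(P)$. Its $\nu$-component stays positive, so independence at the vertices is preserved. Since $t(P)<0$, \eqref{eq:weaktype} shows that the direction of $b_S(P)$ lies strictly between $\pi/2$ and $\omega+\pi/2$, the directions of $b_B$ and $b_A$. By Proposition \ref{prop:corner}(c) the index without the last component of $F$ is $1$. With that component it is $0$. Hence $D_RF$ is invertible.

\emph{Degree.} The index is locally constant, so the zeros of index $0$ form a compact, relatively open subset of the zero set. Fredholm maps are locally proper. This subset therefore has a neighbourhood on whose closure $F$ is proper and $D_RF$ has index $0$, and on whose boundary $F\neq0$. Smale's degree modulo $2$ \cite{Sm} on this neighbourhood does not depend on $\lambda$, and it equals $1$ at $\lambda=0$. So there is a zero with $\lambda=1$.
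\end{proof}

\subsection{Ellipticity}\label{sec:ell}

Fix physical parameters with either $\omega>\beta_w$, or $\beta_s<\omega<\beta_w$ and $L_w\le1$. If $d\cot\omega>-p_*$, they form a triple of kind (I). Otherwise put $p'=-d\cot\omega$ and use instead the triple $(p,-p',\pi-\beta_w(p'))$ of kind (II). It has the same corner, and from now on $\omega$ denotes its angle. We approximate this \emph{target triple} by regular ones, increasing $p$ slightly if $p=p_*$, and increasing $o$ slightly if $o=-p'$.

For kind (II), primes refer to the weak- or critical-type shock through $(-p',d)$. Its normal is $e_\omega$ and its downstream velocity is $v_O$. Define
\[
\Sigma=\{\arg\xi<\beta_w\}\ \text{ if }L_w\ge1,\qquad\Sigma'=\{\arg\xi>\omega\}\ \text{ for kind (II) if }L_w'\ge1,
\]
and let these sets be empty otherwise. Put $E_*=h_w/\kappa=h_w+\frac12c_w^2$.

Consider an $\eps$-flow in the convex case, and let $g=\psi-\ell_w$ and $z_w=v_w-\xi$. Then
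\begin{equation}\label{eq:gid}
E=h_w+\tfrac12|z_w|^2-g,\qquad h=h_w-g-z_w\cdot\nabla g-\tfrac12|\nabla g|^2 .
\end{equation}
We have $g\ge0$ on $\cS$ by convexity, hence on $\cO$ by Lemma \ref{lem:max}(a). By Lemma \ref{lem:max}(b), $\nabla g$ lies in the acute cone spanned by $-e_0$ and $-e_{\beta_w}$. In $\Sigma$ the same is true of $z_w$. Thus
\begin{equation}\label{eq:gsign}
g\ge0\ \text{ in }\cO,\qquad z_w\cdot\nabla g\ge0\ \text{ in }\cO\cap\Sigma .
\end{equation}
The mirror images hold for $g'=\psi-\ell_w'$ and $\Sigma'$, because $\delta\sin\beta\le d$ at $Q$ gives $Q\cdot e_\omega\le\sigma_w'$. Everything said below about $\Sigma$ applies to $\Sigma'$ in the same way.

\begin{proposition}\label{prop:ell}
There are $\eps_n$-flows, with $\eps_n\to0$ and triples converging to the target, that have the following properties.

(a) For each $\eta>0$ and large $n$, $L$ is uniformly less than $1$ outside $\Sigma\cup\Sigma'$ and on $\Sigma\cap\{E\le E_*-\eta\}$.

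(b) In $\Sigma$ we have $h\ge h_w-\kappa(E_*-E)_+-o(1)$, uniformly.
\end{proposition}
\begin{proof}
\emph{The barrier.} Fix $x_0>0$ with $4x_0\le c_w^2-m_w^2$, and likewise for the primed state. Fix a smooth nondecreasing function $\varphi$ with $\varphi(x)=x$ for $x\le x_0/2$ and $\varphi$ constant for $x\ge x_0$. Let $\vartheta>0$ be small. Outside $\Sigma\cup\Sigma'$ put
\[
f(E)=\kappa E+\vartheta\varphi(x_0).
\]
For $\Sigma$, choose $E_*-x_0<E_1<E_2<E_*$ and put
\[
f(E)=\kappa E+\vartheta\varphi(E_1-E)\qquad(E\le E_2).
\]
Continue $f$ smoothly to $E\ge E_2$ with $f'>0$ and $f<\kappa E_2$. We call $\Sigma\cap\{E\ge E_2\}$, together with its primed counterpart, the \emph{flat zone}. Outside it $f'=\kappa+O(\vartheta)$ and $f''=O(\vartheta)$.

In the convex case, on the ray $\arg\xi=\beta_w$ in $\cO$ we have $|z_w|\le m_w$. By \eqref{eq:gid} and \eqref{eq:gsign}, $E\le E_*-2x_0$ there, so the two formulas for $f$ agree near the ray. In the concave case the ray misses $\cO$. Hence $\Phi=h-f(E)$ is as smooth as $v$.

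We show that $\Phi\ge0$ if $\vartheta$ is small, independently of $E_1$ and $E_2$, and if then $\eps$ is small and the triple is close to the target. Letting $E_1\uparrow E_*$ along a diagonal sequence gives (a) and (b).

Suppose that $\Phi$ has a negative minimum. At that point $h<\kappa E+C\vartheta$, so $L^2\ge1-C\vartheta$ and $1-\Lambda=O(\vartheta+\eps)$. If the point is in the flat zone, then $h<\kappa E$, so $L>1$.

\emph{Vertices and the artificial wall.} At $P$ we have $h=h_w>f(E)$. For kind (I), $L=0$ at $O$, and $L=m/c\le1-1/C$ at $Q$. For kind (II) we have $O\cdot e_\omega<Q\cdot e_\omega\le\sigma_w'$, and $O\cdot e_\omega\to\sigma_w'$ as $o\downarrow-p'$. Hence $\overline A$ shrinks to the point $(-p',d)$ and $v(Q)\to v_O$. By Lemma \ref{lem:max}(b), the values of $v$ on $A$ lie between $v(Q)$ and $v_O$. So the state on $\overline A$ tends to the primed state, uniformly in $\eps$, and $\Phi>0$ there.

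\emph{Interior and physical walls.} On $B$, and on $A$ for kind (I), both $z$ and $Hz$ are tangential. So the normal derivative of $\Phi$ vanishes, by \eqref{eq:grad}. At a minimum there or in $\Omega$ we therefore have $\nabla\Phi=0$ and $\nabla^2\Phi\ge0$.

By \eqref{eq:grad}, $Hz=f'z$. In a frame with first axis along $z$ this gives $H=f'\operatorname{diag}(1,\Lambda-1)$. It also gives $(z\cdot\nabla)(z/|z|)=0$. Differentiating the equation in the direction $z$ therefore yields
\[
\sum_jz_j\,a:\nabla^2\psi_j=f'\,z\cdot\nabla\Lambda,\qquad z\cdot\nabla\Lambda=\Lambda_\eps'L^2\big[(2+(\gamma-1)L^2)f'-2\big].
\]
Now $\nabla^2h=-\sum_jz_j\nabla^2\psi_j-H^2+H$ and $\nabla^2E=I-H$. Hence
\begin{align*}
a:\nabla^2\Phi&=-f'\,z\cdot\nabla\Lambda-f'^2(1-\Lambda)(2-\Lambda)-f'(2-\Lambda)-f''(1-\Lambda)|z|^2\\
&\le-f'\,(1+z\cdot\nabla\Lambda)+|f''|(1-\Lambda)|z|^2 .
\end{align*}
In the flat zone $\nabla\Lambda=0$ and $1-\Lambda=\eps$, so the right side is negative for small $\eps$. Elsewhere either $\nabla\Lambda=0$ or $L^2=1+O(\vartheta)$. Since $(\gamma+1)\kappa=2$, in both cases $z\cdot\nabla\Lambda=O(\vartheta)$. The right side is then $-\kappa+O(\vartheta)<0$. This is a contradiction.

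\emph{The shock.} At a minimum on $S$ we have $t^2\ge c^2-m^2-C\vartheta\ge1/C$. By \eqref{eq:grad} and \eqref{eq:Hshock},
\[
0=\Phi_\tau=t\big((\delta+m\delta')k-f'\big),\qquad\Phi_\nu=mH_{\nu\nu}+tH_{\nu\tau}-mf' .
\]
So $k=f'/(\delta+m\delta')>0$. The equation, with $1-\Lambda=O(\vartheta+\eps)$, gives
\[
H_{\nu\nu}=k\big(2m\delta'-m^2\delta/t^2+O(\vartheta+\eps)\big).
\]
Substituting,
\[
\frac{\Phi_\nu}k=\frac{|z|^2}{t^2}\,(t^2\delta'-m\delta)+O(\vartheta+\eps).
\]
By \eqref{eq:dprime}, $t^2\delta'-m\delta\ge\delta c^2/\sigma-C\vartheta$. So $\Phi_\nu>0$, which is impossible at a minimum.
\end{proof}

\subsection{A supersonic obstruction}

\begin{proposition}\label{prop:non}
If $L_w>1$ and $\omega<\beta_w$, there is no global RR.
\end{proposition}
\begin{proof}
Suppose there is one. It is not attached, since $o>0$. Put $g=\psi-\ell_w$, so that $g(P)=0$, $g_B=0$ and $g_A<0$. The equation is elliptic wherever $g\ne0$. The argument that produced the labels in Proposition \ref{prop:shape} leaves no place for a positive maximum of $g$. So $g\le0$.

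Since $\nabla g(O)\ne0$, the corner is not in $Z$. Hence the sonic circle $|\xi-v_w|=c_w$ crosses $B$, and $g$ does not vanish identically on the side facing $O$. By the strong maximum principle, this circle contains a point $e\in\Omega$ near which $g<0$ inside the circle and $g=0$ outside.

Translate and scale so that $v_w=0$ and $c_w=1$. Then
\[
z=\nabla g-\xi,\qquad c^2=1+(\gamma-1)\big(\xi\cdot\nabla g-g-\tfrac12|\nabla g|^2\big).
\]
Let $r=|\xi-e/10|$ and $n=\nabla r$. For small $x_0$ and $0<\mu\le x_0$, the lens $K=\{r\le\frac9{10}+\mu,\ |\xi|\ge1-x_0\}$ lies in a small neighbourhood of $e$. On $K$ put
\[
x=\tfrac9{10}+\mu-r\in[0,2x_0],\qquad u=2\mu^{1/4}(x+\mu)^{3/4}\ge2\mu,\qquad g_*=-\int_0^xu\,dx .
\]
If $\mu$ is small, then $g\le g_*$ on $\partial K$.

Suppose $g-g_*$ has a positive interior maximum. There $\nabla g=un\ne0$, so the point is not in $Z$ and the equation is elliptic. Also $c^2\ge1$, $c^2$ is close to $1$, and
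\[
0\le-z\cdot n\le r+\tfrac1{10}-u\le1-(x+\mu).
\]
Since $du/dx=\frac34u/(x+\mu)$, we obtain
\[
(c^2I-z\otimes z):\nabla^2g_*\le-\tfrac34(2-x-\mu)\,u+c^2u/r<0 .
\]
This contradicts $\nabla^2(g-g_*)\le0$. Hence $g(e)\le g_*(e)<0$, whereas $g(e)=0$.
\end{proof}

\subsection{The transition criterion}

\begin{theorem}\label{th:main}
Let $\gamma>1$, $d>0$, $p\ge p_*$ and $\arg P<\omega<\pi$. A global RR exists if and only if
\begin{itemize}
\item[(i)] $\omega\ge\beta_w$, or
\item[(ii)] $\beta_s<\omega<\beta_w$ and $L_w\le1$.
\end{itemize}
It can be chosen so that the reflected shock is convex in case (i), concave in case (ii), and attached exactly when $d\cot\omega\le-p_*$.
\end{theorem}
\begin{proof}
\emph{Necessity.} Let $\omega<\beta_w$, so that the shock is not attached. Proposition \ref{prop:non} gives $L_w\le1$. Then $Z\subset\{P\}$, and Proposition \ref{prop:shape} gives $\omega>\beta_s$.

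\emph{Sufficiency.} For $\omega=\beta_w$ take the trivial RR. Otherwise take the flows of Proposition \ref{prop:ell}. By Proposition \ref{prop:bounds}, a subsequence of the domains converges to a Lipschitz domain $\Omega$. Define $Z$ for this domain, and $Z'$ if the target is of kind (II). We show that the conclusion of Proposition \ref{prop:cont} on the oscillation holds at every $X\in\cO$, and that $L$ is uniformly less than $1$ near each $X\notin Z\cup Z'$.

If $\Sigma$ and $\Sigma'$ are empty, both statements follow from Propositions \ref{prop:ell}(a) and \ref{prop:cont}.

In the convex case, \eqref{eq:gid} and \eqref{eq:gsign} give $E_*-E\ge\frac12(c_w^2-|z_w|^2)$. So Propositions \ref{prop:ell}(a) and \ref{prop:cont} apply at each $X\notin Z\cup Z'$. In $\Sigma$, the same formulas and Proposition \ref{prop:ell}(b) give
\[
g+\tfrac12|\nabla g|^2\le h_w-h\le\tfrac\kappa2\big(c_w^2-|z_w|^2\big)_++\kappa g+o(1).
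\]
As $\kappa<1$, it follows that $g_n(X_n)\to0$ and $v_n(X_n)\to v_w$ whenever $X_n\to X\in Z$. The set $Z'$ is treated in the same way.

There remains the concave case with $L_w=1$, where $E(P)=E_*$. By Lemma \ref{lem:max}(a), $\psi-O\cdot\xi$ has its minimum on $\cS$, hence at $P$. This says that
\[
E\le E_*-\tfrac12\big(|P-O|^2-|\xi-O|^2\big).
\]
In the triangle containing $\Omega$, the unique point farthest from $O$ is $P$. So Propositions \ref{prop:ell}(a) and \ref{prop:cont} apply at each $X\ne P$.

At $X=P$ we must show that $v_n$ converges on the curves $\Gamma_n$ of \eqref{eq:CL}. On these curves $\xi\to P$ and $E\to E_*$. So $1-\Lambda$ is bounded below as long as $v$ stays in a compact subset of the disc $\{|v-P|<c_w\}$. At the shock end of $\Gamma_n$, $v_n$ tends along a subsequence to a point $v_0$ of the polar with $\beta\in[\omega,\beta_w]$. This point lies in the disc or equals $v_w=P-c_we_0$. By Lemma \ref{lem:max}(b), all values of $v_n$ lie in the closed cone with vertex $v_w$ spanned by $e_0$ and $e_{\beta_w}$. As $\beta_w<\pi/2$, all points of this cone near $v_0$, other than $v_0$ itself, lie in the disc. By \eqref{eq:CL}, $v_n(\Gamma_n)$ cannot cross a fixed small annulus around $v_0$. Thus $v_n\to v_0$ on $\Gamma_n$, and the proof of Proposition \ref{prop:cont} applies.

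By the Arzel\`a--Ascoli theorem, a subsequence of $(\psi_n,v_n)$ now converges uniformly to $(\psi,\nabla\psi)$, with $\psi\in C^1(\cO)$. The normals $v_n/|v_n|$ converge as well. So $\cS$ is $C^1$, $\beta$ is monotone from $\beta_w$ to $\omega$, and \eqref{eq:rh} and \eqref{eq:slip} hold. For kind (I) we have $Q\ne O$, by Proposition \ref{prop:cont}. For kind (II) the artificial wall has shrunk to $O$, so the shock is attached. The physical opposite wall then borders only gas at rest.

Near each point outside $Z\cup Z'$ the cutoff is inactive for large $n$. So $\psi$ solves \eqref{eq:pf} there, with $L<1$, and it is locally $W^{2,2}$ by \eqref{eq:energy}. Near $S$ we may flatten the boundary by using $\psi$ as a coordinate. Proposition \ref{prop:corner}(a) and Schauder theory then give smoothness up to the boundary, away from the vertices. On $Z$ and $Z'$ the limit is the required constant state. Since $\rho z$ is continuous across the sonic arcs, \eqref{eq:pf} holds weakly in all of $\Omega$.
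\end{proof}

\begin{corollary}
In the classical wedge problem for polytropic potential flow, a global RR exists for every incident shock and every wedge angle for which local RR exists, including the detachment angle.
\end{corollary}
\begin{proof}
Here $\omega>\pi/2>\beta_w$.
\end{proof}

\section{Corner domains}

We collect the elliptic estimates used above. They rest on Bojarski's treatment of the Beltrami equation \cite{Boj}.

\subsection{Reflection}

\begin{lemma}\label{lem:bel}
Let $\Pi$ be the plane, a half-plane, or a sector of angle less than $\pi$; it has zero, one or two sides. Let $G\in W^{1,2}(\Pi;\R^2)$ have bounded support, with $G_j=0$ on the $j$-th side. Suppose that, for a fixed choice of sign,
\[
|\nabla G|^2\le\pm K\det\nabla G+f^2 .
\]
Then $\|\nabla G\|_{L^q}\le C\|f\|_{L^q}$ for $2\le q\le q_0$. Here $q_0>2$ and $C$ depend only on $K$ and the angle.
\end{lemma}
\begin{proof}
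Map the sector linearly to a quadrant. Across the $j$-th side extend $G_j$ oddly and the other component evenly. This preserves the Jacobian, so we may assume $\Pi=\mathbb C$. After conjugating if necessary, the inequality gives $\bar\partial G=\mu\,\partial G+\tilde f$ with $\|\mu\|_\infty\le\mu_0(K)<1$ and $|\tilde f|\le C|f|$.

Now $\partial G=\mathcal S\bar\partial G$, where $\mathcal S$ is the Beurling transform. Its norm on $L^q$ tends to $1$ as $q\to2$. So the Neumann series for $(I-\mu\mathcal S)^{-1}$ converges on both $L^2$ and $L^q$, for $q$ near $2$.
\end{proof}

\subsection{Regularity and Fredholm index}

Let $T$ be a triangle with sides $B,S,A$ in counterclockwise order, and let $a$ be continuous and positive definite on $\overline T$. On each side $j$ let $b_j$ be a nonvanishing vector field, and suppose that the two fields at each vertex are independent. The exponent $q_0>2$ below depends only on $T$ and on bounds for ellipticity, size and independence.

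\begin{proposition}\label{prop:corner}
(a) Let $u\in C^1(\overline T)\cap W^{2,2}(T)$, with $a:\nabla^2u$ bounded. Suppose that $G_j(x,u,\nabla u)=0$ on side $j$, where $G_j$ is smooth and $\partial G_j/\partial(\nabla u)=b_j$. Then $u\in W^{2,q_0}$. The bound is uniform on $C^1$-precompact families with uniform data, and the statement holds locally.

(b) If $2<q\le q_0$ and $b_j\in W^{1,q}(T)$, then
\[
u\mapsto\big(a:\nabla^2u,\ (b_j\cdot\nabla u)_j\big),\qquad W^{2,q}(T)\to L^q(T)\times\prod_jW^{1-1/q,q},
\]
has closed range and finite-dimensional kernel. Terms of lower order, with coefficients in $L^q$ in the interior and in $W^{1,q}$ on the sides, are compact perturbations.

(c) Suppose the $b_j$ are constant, and a line rotating counterclockwise through a half-turn is parallel to $b_B,b_S,b_A$ in this order. Then the index is $1$ for $q>2$ close to $2$.
\end{proposition}
\begin{proof}
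Ellipticity gives $|\nabla^2u|^2\le-K\det\nabla^2u+C|a:\nabla^2u|^2$.

(a) Near a point of $\overline T$, take the functions $G_j$ of the sides through that point. Complete them, if necessary, by constant directional derivatives of $u$, to a pair $G$ with $\nabla G=N\nabla^2u+O(1)$ and $N$ invertible. Locally $\det N$ has a fixed sign. So $G$ times a cutoff function satisfies the hypothesis of Lemma \ref{lem:bel}, with bounded $f$.

(b) Argue in the same way with $G_j=b_j\cdot\nabla u-g_j$, where $g_j\in W^{1,q}(T)$ extends the boundary value of $b_j\cdot\nabla u$. This bounds $\|u\|_{W^{2,q}}$ by the norm of the image of $u$ plus $\|u\|_{C^1}$. The embedding $W^{2,q}\subset C^1$ is compact, which proves both claims.

(c) By (b), the index is unchanged by continuous deformations within our class. Apply an orientation-preserving affine map, deform $a$, and rotate the three directions while keeping them distinct. We reach the Laplacian on $\{\zeta_1,\zeta_2>0,\ \zeta_1+\zeta_2<1\}$, with the normal derivative on the legs $B,A$ and the tangential derivative on the hypotenuse $S$.

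Any boundary data are attained by some function in $W^{2,q}$. Indeed, by the trace theorem for polygons \cite[Section 1.5.2]{Gr}, Dirichlet and Neumann traces may be prescribed freely, provided they define a single value and a single gradient at each vertex. Independence of the $b_j$ lets us arrange this.

For zero boundary data, $u$ is constant on $S$. Even reflection in the legs gives a Dirichlet problem on a square, which is uniquely solvable in $W^{2,q}$ by odd reflection. So the operator is onto, and its kernel consists of the constants.
\end{proof}

\end{document}
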